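\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,scale=0.8]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\skp}[2]{\langle #1,\,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
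\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Unbounded growth of standing waves in focusing DNLS equations\\
\emph{Dynamical approach via inelastic phonon scattering}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cubic discrete nonlinear Schr\"odinger equation on $\Z^d$, $d\geq3$, has solutions with bounded initial data whose amplitude tends to infinity. In fact every large ground state, although orbitally stable in $\ell^2$, can be steered along any prescribed path of large frequencies by an initial perturbation that is arbitrarily small in $\ell^p$, $p>2$. It follows that bounded i.i.d.\ data almost surely produce unbounded solutions if their law is spread over a large disc. The main step is to show that small waves scatter inelastically off the standing wave at every large frequency, through a resonance whose order grows linearly with the frequency.
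\end{abstract}

\noindent Keywords: \emph{discrete nonlinear Schr\"odinger equation (DNLS), standing waves, breathers, energy localization, inelastic scattering, Arnold diffusion}

\smallskip\noindent MSC (2020): 37K60, 35Q55, 37K45

\section{Introduction}

Discrete nonlinear Schr\"odinger equations (DNLS) model waveguide arrays and condensates in optical lattices, and they are the usual testing ground for the localization of energy in nonlinear lattices, see the survey \cite{EJ03}. In this paper we show that such localization can go on forever: bounded initial data can produce a peak whose height tends to infinity.

\medskip\noindent
We consider the cubic equation
\begin{align}\label{DNLS}
\iu\dot A_j+\alpha(\Delta A)_j+|A_j|^2A_j=0,\qquad(\Delta A)_j=\sum_{|j'-j|=1}A_{j'},\qquad j\in\Z^d,
\end{align}
where $|j|=|j_1|+\dots+|j_d|$. After rescaling time and amplitude, and after the substitution $A_j\rightsquigarrow(-1)^{|j|}A_j$ if $\alpha<0$, we may assume $\alpha=1$. Standing waves, or breathers, are solutions $A(t)=e^{\iu\si t}u$ with a real and localized profile, so that
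\begin{align}\label{SW}
\si u=\Delta u+u^3.
\end{align}
They have been constructed by continuation from the uncoupled lattice \cite{MA94} and by constrained optimization \cite{Wei99}. Herrmann \cite{Her11} refined the second method and obtained, on $\Z$ and for a large class of nonlinearities, families of even and unimodal waves that are parametrized by the power $\sum_ju_j^2$. These results describe the family of waves statically. We ask whether a single solution can travel along it.

\medskip\noindent
Much of the physical interest in breathers comes from the observation that they grow at the expense of a background of small waves, or phonons \cite{DP93,RABT00}. Statistical arguments predict that this growth is the typical behaviour in a large part of phase space \cite{RCKG00}. On the other hand, a tall breather oscillates far outside the phonon band and hardly interacts with its surroundings. The perturbation theory of Johansson and Aubry \cite{JA00,Joh01} for $d=1$ shows that all growth and decay processes of lowest order disappear above a limit frequency, see also \cite[\S9]{EJ03}. It is therefore not clear whether the height that can be reached from a bounded background is finite.

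The conservation laws do not decide this question, because bounded data may have infinite power. The rigorous results we know of are upper bounds. Dodson, Soffer and Spencer \cite{DSS20} proved that solutions on $\Z$ with bounded data grow at most like $t^{1/2}$, and Vuoksenmaa \cite{Vuo23} controls the dynamics for non-decaying data on $\Z^d$. To our knowledge, no bounded datum with an unbounded solution was known for \eqref{DNLS} in any dimension.

\subsection{Dynamical setting}

Since $\frac{\mathrm d}{\mathrm dt}|A_j|\leq(\Delta|A|)_j$, equation \eqref{DNLS} defines a global flow on each $\ell^p$, $1\leq p\leq\infty$, which is Lipschitz continuous on bounded sets for bounded times. For large $\si$, equation \eqref{SW} has a positive solution $u_\si$ close to $\sqrt\si\,\delta_0$, see Lemma \ref{Lem:Waves}. Up to shifts and phases, these are the ground states of large power \cite[\S5]{Wei99}. We write
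\begin{align*}
\calO_\si=\{e^{\iu\theta}u_\si\,:\,\theta\in\R\}.
\end{align*}
A solution that starts $\ell^2$-close to $\calO_\si$ splits, as $t\to\pm\infty$, into dispersive radiation and a standing wave with some frequency $\si_\pm$. The scattering is \emph{inelastic} if $\si_+\neq\si_-$.

Phonons $e^{\iu(k\cdot j+E(k)t)}$ have frequencies $E(k)=2\sum_{i=1}^d\cos k_i\in[-2d,2d]$. The breather can gain power by absorbing $n+1$ phonons of frequency $E_1$ and emitting $n$ phonons of frequency $E_2$, provided that
\begin{align}\label{Res}
\si=(n+1)E_1-nE_2 .
\end{align}
This forces $2n+1\geq\si/(2d)$. To reach infinite height we must therefore show that certain coefficients of arbitrarily high order do not vanish. Moreover, we need this for \emph{every} large $\si$, since a single exceptional frequency could stop the growth.

\subsection{Sketch of the proof and main result}

We compute the amplitude of the process \eqref{Res} for plane waves and continue it analytically to complex wave vectors, for which the phonons grow exponentially in one direction. The amplitude becomes singular when the total growth rate reaches the decay rate of $u_\si$. The strength of the singularity involves only interactions far away from the breather, and is given by a rational function $M$ on an algebraic curve. We show that $M$ is nonzero near infinity on every component of this curve. Hence the amplitude is not identically zero, and this implies that the scattering is inelastic. By time reversal and continuity, any two nearby frequencies are then joined by a heteroclinic solution. We finally glue infinitely many of these solutions together, placing each new phonon packet so far in the past that it has dispersed.

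\medskip\noindent
This leads to the following result.

\begin{theorem}\label{Thm:Main}
For each $d\geq3$ there is a number $\si_*>0$ with the following property. Let $p\in(2,\infty]$, let $\delta>0$, and let $\si:[0,\infty)\to(\si_*,\infty)$ be any continuous function. Then there exist a solution $A\in C^1(\R;\ell^p)$ to \eqref{DNLS} and a homeomorphism $s$ of $[0,\infty)$ such that
\begin{align*}
\norm{A(0)-u_{\si(0)}}_p\leq\delta,\qquad\dist_{\ell^p}\big(A(t),\,\calO_{\si(s(t))}\big)\leq\delta\quad\text{for all }t\geq0.
\end{align*}
\end{theorem}

\begin{corollary}\label{Cor:Main}
For each $d\geq3$ there is a number $R_*>0$ such that the following holds.
\begin{enumerate}
\item There is a solution with $A(0)\in\ell^3$, $\norm{A(0)}_\infty\leq R_*$, and $|A_0(t)|\to\infty$ as $t\to\infty$.
\item Let the $A_j(0)$ be independent and identically distributed, with a compactly supported law whose support contains the disc $\{|z|\leq R_*\}$. Then $\sup_{t\geq0}\norm{A(t)}_\infty=\infty$ almost surely.
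\item Spatially periodic data with $\norm{A(0)}_\infty\leq R_*$ admit no bound on $\sup_{t\geq0}\norm{A(t)}_\infty$ that is independent of the period.
\end{enumerate}
\end{corollary}

Some comments on these statements and on related work are in order.
\begin{enumerate}
\item The condition $p>2$ is sharp, because the $\ell^2$-norm is conserved. The function $\si$ need not be monotone, so the breather can also be made to shrink or to oscillate between very different heights.
\item Theorem \ref{Thm:Main} is a form of Arnold diffusion \cite{Arn64} with an infinite drift of the action. Chains of heteroclinic connections have produced unbounded energy growth in periodically forced systems \cite{DLS00}, and transport of finite energy in pendulum lattices with suitably chosen couplings \cite{KLS14,GG22}. Here the equation is autonomous and fixed, and there is no genericity assumption. The analogous question for dispersive PDEs concerns unbounded Sobolev norms, see for instance \cite{HPTV15}.
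\item The stability theory in \S\ref{sec:Setting} follows known lines. It combines the modulation method \cite{SW90} with lattice dispersion \cite{SK05,MP10}. The idea of comparing the radiation with the linear flow on the punctured lattice is due to Bambusi \cite{Bam13} and to Maeda and Yoneda \cite{MY21}, who treat $d=1$. Amplitudes on resonance manifolds were used as obstructions to integrability by Zakharov and Schulman \cite{ZS88}, and testing with exponentially growing waves is familiar from Calder\'on's inverse problem. The main new ingredient is Theorem \ref{Thm:Inelastic}.
\item We obtain no growth rate, and we do not show that a tall breather can be created from \emph{small} bounded data. The cubic equation with $d\leq2$ also remains open, since our proof needs small $\ell^2$-data to scatter.
\end{enumerate}

In \S\ref{sec:Setting} we describe the flow near the standing waves and formulate the inelasticity theorem, which is proved in \S\ref{sec:Inelastic}. The gluing argument and the proofs of the main results are given in \S\ref{sec:Growth}.

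\section{Setting and properties of the flow near standing waves}\label{sec:Setting}

From now on $d\geq3$ and $\alpha=1$. The number $\si_*$ will be enlarged finitely many times, in a way that depends only on $d$.

\subsection{Notations}

We use the bilinear pairing $\skp fh=\sum_jf_jh_j$, the bracket $\jb t=1+|t|$, and the spaces $\ell^2_\pm$ with norms $\norm f_\pm=\norm{e^{\pm|j|}f}_2$. We denote by $\Delta_*$ the restriction of $\Delta$ to $\Z^d_*=\Z^d\setminus\{0\}$, with the Dirichlet condition at $0$, and we set
\begin{align*}
U(t)=e^{\iu t\Delta_*},\qquad\calD F(t)=\int_0^tU(t-s)F(s)\dd s .
\end{align*}
Radiation is measured in the norms
\begin{align*}
\norm r_{S(I)}&=\norm r_{L^2(I;\ell^2_-)}+\norm r_{L^3(I;\ell^6)}+\norm r_{L^\infty(I;\ell^6)},\\
\norm r_W&=\norm{\jb t^{4/5}r}_{L^2\ell^2_-}+\norm{\jb t^{4/15}r}_{L^3\ell^6}+\norm r_{L^3\ell^3}+\norm r_{L^\infty\ell^2}.
\end{align*}
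The time interval is $(0,\infty)$ unless another one is indicated. The space $\calA=\{b:\jb t^{4/5}b\in L^2(0,\infty)\}$ is contained in $L^1$. It is a convolution algebra because $\jb t^{4/5}\leq\jb{t-s}^{4/5}+\jb s^{4/5}$.

\begin{lemma}\label{Lem:Waves}
For $\si>\si_*$, equation \eqref{SW} has a positive solution $u_\si$ that is analytic in $\si$ with respect to the norm $\sum_je^{4|j|}|f_j|$. In this norm, and with $u'_\si=\partial_\si u_\si$,
\begin{align*}
u_\si=\si^{1/2}\big(\delta_0+O(\si^{-1})\big),\qquad u_\si'=\tfrac12\si^{-1/2}\big(\delta_0+O(\si^{-1})\big).
\end{align*}
\end{lemma}

\begin{proof}
The profile $f=\si^{-1/2}u$ has to solve $f-f^3=\si^{-1}\Delta f$, and the analytic implicit function theorem applies at $f=\delta_0$, $\si^{-1}=0$. On $\Z^d_*$ we have $(\si-u^2-\Delta_*)u=u_0\Delta\delta_0$ with $\si-u^2>4d$, so the Neumann series shows that $u>0$.
\end{proof}

For $u=u_\si$ we record the identities
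\begin{align}\label{Kernel}
(\si-\Delta-u^2)u=0,\qquad(\si-\Delta-3u^2)u'=-u,\qquad\skp u{u'}=\tfrac12+O(\si^{-1}).
\end{align}

\subsection{Linear estimates}

For real $\la$ we consider the Green operator
\begin{align}\label{Green}
G_\la=(\la+\iu0-\Delta)^{-1}=-\iu\int_0^\infty e^{\iu s(\la-\Delta)}\dd s
\end{align}
and denote its convolution kernel by $G_\la(j)$.

\begin{lemma}\label{Lem:Linear}
The following holds with constants that depend only on $d$.
\begin{enumerate}
\item $\norm{Uf}_S\lesssim\norm f_2$ and $\norm{\calD F}_S+\norm{\calD F}_{L^\infty\ell^2}\lesssim\norm F_{L^2\ell^2_++L^1\ell^2}$.
\item $\norm{Uf}_W\lesssim\norm f_1$. Moreover, $\norm{\calD F}_W$ is controlled by each of the two quantities
\begin{align*}
\norm{\jb t^{4/5}F}_{L^2\ell^2_+},\qquad\norm F_{L^1\ell^1}+\norm{\jb t^{4/5}F}_{L^1\ell^2}.
\end{align*}
\item If $f\in\ell^2$ and $p>2$, then $\norm{U(t)f}_p\to0$ as $|t|\to\infty$.
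\item $\norm{G_\la}_{\ell^1\to\ell^\infty}\lesssim1$ and $\norm{G_\la\delta_0}_\infty\lesssim|G_\la(0)|$ for all $\la\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} We first show that, both for $U$ and for $e^{\iu t\Delta}$, assertions 1 and 2 follow from
\begin{align*}
\text{(a)}\ \ \norm{Uf}_W\lesssim\norm f_1,\qquad\qquad\text{(b)}\ \ \norm{Uf}_{L^3\ell^6}\lesssim\norm f_2.
\end{align*}
By (a), the even function $\norm{U(t)}_{\ell^2_+\to\ell^2_-}\leq\sum_je^{-|j|}\norm{U(t)\delta_j}_-$ belongs to $\calA$. Hence $\calD$ maps $L^2\ell^2_+$ to $L^2\ell^2_-$, with or without the weight $\jb t^{4/5}$. The $TT^*$ argument gives $\norm{Uf}_{L^2\ell^2_-}\lesssim\norm f_2$ and the dual estimate. Assertion 1 now follows from (b), Minkowski's inequality, and the Christ--Kiselev lemma \cite{CK01}. The latter states that an integral operator which is bounded from $L^q$ to $L^{q'}$ with $q<q'$ remains bounded if its kernel is restricted to $s<t$.

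Splitting the time weights as above, we see that the $W$-norm of $1_{t>s}U(t-s)f$ is at most $C\norm f_1+C\jb s^{4/5}\norm f_2$. For the last three parts of this norm, $\jb s^{4/15}$ suffices in place of $\jb s^{4/5}$. Integrating in $s$ and using $\jb s^{-8/15}\in L^2$ we obtain assertion 2.

\emph{Step 2.} The kernel $g(t)=e^{\iu t\Delta}\delta_0$ is the product $g_j(t)=\prod_i\iu^{j_i}J_{j_i}(2t)$ of Bessel functions. We use $\sum_nJ_n(2t)^2=1$, the classical van der Corput bound
\begin{align*}
|J_n(2t)|\lesssim\jb t^{-1/4}\big(\jb t^{1/3}+\big||n|-2|t|\big|\big)^{-1/4},
\end{align*}
and $|J_n(2t)|\leq(e/4)^{|n|}$ for $|n|\geq4|t|$. These give $\norm{g(t)}_\infty\lesssim\jb t^{-1}$. Hence $\norm{e^{\iu t\Delta}}_{\ell^{6/5}\to\ell^6}\lesssim\jb t^{-2/3}$, and (b) follows from $TT^*$ and the Hardy--Littlewood--Sobolev inequality.

The same bounds give $\sum_nJ_n(2t)^4\lesssim\jb t^{-1}\log(2+|t|)$. By interpolation, $\norm{g(t)}_3^3\lesssim\jb t^{-3/2}$ and $\norm{g(t)}_6^3\lesssim\jb t^{-5/2}$ up to logarithmic factors. By H\"older's inequality,
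\begin{align}\label{gA}
\sup_j\norm{g_j}_\calA^2\leq\sup_n\int_0^\infty\jb t^{8/5}J_n(2t)^6\dd t\lesssim\sup_n\int_0^\infty\frac{\jb t^{1/10}\dd t}{(\jb t^{1/3}+||n|-2t|)^{3/2}}<\infty.
\end{align}
This proves (a) for $e^{\iu t\Delta}$.

\emph{Step 3.} Extend $w=Uf$ by $w_0=0$ and put $\mu=(\Delta w)_0$. Then
\begin{align}\label{Dirichlet}
w(t)=e^{\iu t\Delta}f-\iu\int_0^tg(t-s)\mu(s)\dd s.
\end{align}
Evaluating at $j=0$ and applying $1+\partial_t$ we find $\mu+b*\mu=h$, where $b=g_0+\dot g_0\in\calA$ and $\norm h_\calA\lesssim\norm f_1$. The Laplace transforms satisfy
\begin{align*}
1+\tilde b(z)=(1+z)\tilde g_0(z),\qquad\tilde g_0(z)=\int\frac{\varrho(\la)\dd\la}{z-\iu\la}.
\end{align*}
Here the density of states $\varrho$ is a $d$-fold convolution of arcsine densities. It is continuous, and positive precisely on $(-2d,2d)$. Thus $\Re\tilde g_0(z)>0$ if $\Re z>0$ or $z\in\iu(-2d,2d)$, and $\Im\tilde g_0\neq0$ on the rest of the imaginary axis. So $|1+\tilde b|$ is bounded below on $\Re z\geq0$.

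It follows that $\tilde b/(1+\tilde b)$ belongs to the Hardy space. Its boundary values lie in $H^{4/5}(\R)$, because their differences are dominated by those of $\tilde b$. It is therefore the transform of some $b_1\in\calA$, and $\mu=h-b_1*h$ satisfies $\norm\mu_\calA\lesssim\norm f_1$. Now \eqref{Dirichlet} and assertion 2 for $e^{\iu t\Delta}$ give (a) for $U$. By Step 1, (a) alone implies $\norm\mu_{L^2}\lesssim\norm f_2$, so \eqref{Dirichlet} also gives (b) for $U$.

\emph{Step 4.} For $f\in\ell^1$ the function $\norm{U(t)f}_3^3$ is integrable and Lipschitz, so it tends to zero. Assertion 3 follows by interpolation and density. Assertion 4 follows from \eqref{gA}, from the continuity of $G_\la(0)=-\iu\tilde g_0(-\iu\la)\neq0$, and from the Neumann series for large $|\la|$.
\end{proof}

\subsection{Asymptotic frequencies and transitions}

Given a sequence $\rho$ on $\Z^d_*$, let $\Pi_\om\rho$ be its extension to $\Z^d$ whose value at $0$ is fixed by
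\begin{align}\label{Orth}
\skp{u_\om}{\Re\Pi_\om\rho}=\skp{u_\om'}{\Im\Pi_\om\rho}=0.
\end{align}
Lemma \ref{Lem:Waves} gives $|(\Pi_\om\rho)_0|\lesssim\om^{-1}\norm\rho_-$. We represent solutions as
\begin{align*}
A=e^{\iu\theta}(u_\om+z),\qquad z=\Pi_\om(e^{-\iu\theta}r).
\end{align*}
Since $\skp{u_\om}{u_\om'}\neq0$, the variables $(\theta,\om,r)$ are real-analytic local coordinates as long as $\om$ stays in a compact set and $\norm r_-$ is small. As $A-r$ is exponentially localized, this is true in every $\ell^p$.

With $u=u_\om$, $F_1=\dot\theta-\om$, $F_2=\dot\om$ and $Q=u(z^2+2|z|^2)+|z|^2z$, equation \eqref{DNLS} reads
\begin{align*}
\iu\dot z+(\Delta-\om)z+2u^2z+u^2\bar z+Q-F_1(u+z)+\iu F_2u'=0.
\end{align*}
We test the imaginary part with $u$ and the real part with $u'$. By \eqref{Kernel} and \eqref{Orth},
\begin{align*}
\skp{u'}{u-\Re z}F_2-\skp u{\Im z}F_1&=-\skp u{\Im Q},\\
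\skp{u'}{u+\Re z}F_1-\skp{u''}{\Im z}F_2&=\skp{u'}{\Re Q}.
\end{align*}
This determines $F_1$ and $F_2$, and \eqref{DNLS} becomes
\begin{align}\label{Mod}
\begin{split}
&\dot\theta=\om+F_1(\om,e^{-\iu\theta}r),\qquad\dot\om=F_2(\om,e^{-\iu\theta}r),\\
&\iu\dot r+\Delta_*r+e^{\iu\theta}F_3(\om,e^{-\iu\theta}r)+|r|^2r=0,
\end{split}
\end{align}
where $F_3$ is the restriction to $\Z^d_*$ of
\begin{align*}
z_0\Delta\delta_0+2u^2z+u^2\bar z+u(z^2+2|z|^2)-F_1u+\iu F_2u'.
\end{align*}
By Lemma \ref{Lem:Waves}, the functions $F_i(\om,\rho)$ are real-analytic for small $\norm\rho_-$, and $F_3$ takes values in $\ell^2_+$. Both $F_1$ and $F_2$ are $O(\norm\rho_-^2)$. Moreover $F_3(\om,0)=0$, and the norm of $\partial_\rho F_3(\om,0)$ is at most $C(d)/\om$. We take $\si_*$ so large that this norm, multiplied by any of the constants in Lemma \ref{Lem:Linear}, is at most $1/4$.

In the rest of this section and in \S\ref{sec:Growth}, $\calK\subset(\si_*,\infty)$ is a compact interval. Constants and smallness conditions may depend on $\calK$.

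\begin{lemma}\label{Lem:Stability}
Suppose that $\om(t_0)\in\calK$, $r(t_0)\in\ell^2$, and that $\eta=\norm{Ur(t_0)}_S$ is small. Then the solution to \eqref{Mod} exists for $t\geq t_0$ and satisfies
\begin{align*}
\norm r_{S(t_0,\infty)}\lesssim\eta,\qquad\norm{r(t)-U(t-t_0)r(t_0)}_2\lesssim\eta,\qquad\int_{t_0}^\infty|F_1|+|F_2|\dd t\lesssim\eta^2.
\end{align*}
As $t\to\infty$, both $\om(t)$ and $U(-t)r(t)\in\ell^2$ converge.
\end{lemma}

\begin{proof}
We have $\norm{|r|^2r}_{L^1\ell^2}\leq\norm r_S^3$ and $\norm r_-\lesssim\norm r_6$. As long as $\norm r_{S(t_0,t)}$ and $|\om-\om(t_0)|$ are small, Lemma \ref{Lem:Linear} gives
\begin{align*}
\norm r_{S(t_0,t)}\leq\eta+\tfrac12\norm r_{S(t_0,t)},\qquad\int_{t_0}^t|F_1|+|F_2|\dd s\lesssim\norm r_{S(t_0,t)}^2.
\end{align*}
A continuity argument proves the bounds. The convergence follows from the $L^\infty\ell^2$ estimate of Lemma \ref{Lem:Linear} on intervals $(T,\infty)$.
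\end{proof}

Notice that $\norm{r(t_0)}_2$ may be large here. Next we construct the set of solutions with a \emph{given} final frequency. On this set the phase does not drift, and this makes the dependence on the data analytic, uniformly in time.

\begin{lemma}\label{Lem:Manifold}
For $\si\in\calK$ and small $f\in\ell^1(\Z^d_*)$, system \eqref{Mod} has a solution on $[0,\infty)$ with
\begin{align*}
\theta(0)=0,\qquad r(0)=f,\qquad\om(\infty)=\si,\qquad\norm r_W\lesssim\norm f_1.
\end{align*}
Its initial frequency $\Phi(\si,f)=\om(0)$ is continuous in $(\si,f)$, real-analytic in $f$, and $\Phi(\si,0)=\si$. The map $f\mapsto e^{-\iu\si t}A(t)$ is real-analytic with values in $L^\infty(0,\infty;\ell^2)$.
\end{lemma}

\begin{proof}
We regard $\theta-\si t$ and $\om-\si$ as bounded continuous functions and $r$ as an element of $W$, and we solve
\begin{align*}
\theta-\si t&=\int_0^t\Big(F_1-\int_s^\infty F_2\Big)\dd s,\qquad\om-\si=-\int_t^\infty F_2\dd s,\\
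r&=Uf+\iu\calD\big(e^{\iu\theta}F_3+|r|^2r\big).
\end{align*}
We have
\begin{align*}
\int_0^\infty\jb t^{8/5}(|F_1|+|F_2|)\dd t\lesssim\norm r_W^2,\qquad\norm{|r|^2r}_{L^1\ell^1}+\norm{\jb t^{4/5}|r|^2r}_{L^1\ell^2}\lesssim\norm r_W^3.
\end{align*}
These bounds and Lemma \ref{Lem:Linear}, applied to the power series of the $F_i$, show that the right hand sides define a real-analytic map near zero. Its derivative at zero with respect to the unknowns comes only from $\partial_\rho F_3(\si,0)$ and has norm at most $1/4$. So the map is a contraction on a small ball, uniformly in $\si\in\calK$, and the fixed point is analytic in $f$. For fixed unknowns the map is continuous in $\si$ by dominated convergence, and hence so is the fixed point.
\end{proof}

The time reversal $A(t)\rightsquigarrow\bar A(-t)$ replaces $(\theta,\om,r)(t)$ by $(-\theta,\om,\bar r)(-t)$. If
\begin{align}\label{Match}
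\Phi(\si_+,f)=\Phi(\si_-,\bar f),
\end{align}
then the solution for $(\si_+,f)$ and the reversed solution for $(\si_-,\bar f)$ join to a solution on $\R$ with $\om(\pm\infty)=\si_\pm$. We call it a \emph{transition} from $\si_-$ to $\si_+$ of size $\norm f_1$. The following result says that the scattering is inelastic.

\begin{theorem}\label{Thm:Inelastic}
For every $\si>\si_*$ there are arbitrarily small $f\in\ell^1(\Z^d_*)$ with $\Phi(\si,f)\neq\Phi(\si,\bar f)$.
\end{theorem}

\begin{corollary}\label{Cor:Transitions}
For each small $\eta>0$ there is $\Lambda>0$ such that any $\si_-,\si_+\in\calK$ with $|\si_+-\si_-|\leq\Lambda$ are joined by a transition of size at most $\eta$.
\end{corollary}

\begin{proof}
Fix $\si\in\calK$ and take $f$ from Theorem \ref{Thm:Inelastic} with $\norm f_1\leq\eta$. If $\si_\pm$ are close to $\si$, the continuous function $h\mapsto\Phi(\si_+,h)-\Phi(\si_-,\bar h)$ has opposite signs at $h=f$ and $h=\bar f$. It thus vanishes somewhere on the segment between them, and this is \eqref{Match}. The claim follows by compactness of $\calK$.
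\end{proof}

\section{Inelastic scattering}\label{sec:Inelastic}

In this section we prove Theorem \ref{Thm:Inelastic}. We fix $\si>\si_*$ and write $u=u_\si$. The symbol $o(1)$ refers to $\si\to\infty$ unless another limit is specified.

\subsection{Resonances far from the standing wave}

For wave vectors $\bk_1,\bk_2\in\C^d$ we put
\begin{align*}
q=\bk_1-\bk_2,\qquad E_i=E(\bk_i),\qquad\Omega=E_1-E_2,\qquad D(l)=E_1+l\Omega-E(\bk_1+lq).
\end{align*}
Given $n$, we define $c_0=\tilde c_0=1$ and, for $1\leq l\leq n-1$,
\begin{align}\label{Rec}
\begin{split}
D(l)\,c_l&=\sum_{l_1+l_2+l_3=l-1}c_{l_1}c_{l_2}\tilde c_{l_3},\qquad D(-1-l)\,\tilde c_l=\sum_{l_1+l_2+l_3=l-1}\tilde c_{l_1}\tilde c_{l_2}c_{l_3},\\
M&=\sum_{l_1+l_2+l_3=n-1}c_{l_1}c_{l_2}\tilde c_{l_3}.
\end{split}
\end{align}
The numbers $c_l$ and $\tilde c_l$ are the leading coefficients of the harmonics generated by two plane waves in the empty lattice, and $M$ is the source of the $n$-th harmonic.

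For $|\la|\geq2d$ let $\ka(\la)\geq0$ be the solution to $2\cosh\ka+2d-2=|\la|$. Let $n$ be an even integer closest to $\si/(4d-5)$, and set
\begin{align*}
\ka_0=\ka(\si),\qquad m=2n+1,\qquad y=\ka_0/m .
\end{align*}
Then $y$ is comparable to $\si^{-1}\log\si$. For real parameters with $|s-2y|\leq y/(4m^2)$ and $0\leq n\xi\leq\pi/2$ we choose
\begin{align*}
K=(-\iu\ka_0,0,\dots,0),\quad q=(-\iu s,\pi-\xi,\pi,\dots,\pi),\quad\bk_1=K-nq,\quad\bk_2=K-(n+1)q.
\end{align*}
Modulo $2\pi$ this means
\begin{align}\label{Vectors}
\bk_1=(-\iu y_1,n\xi,0,\dots,0),\qquad\bk_2=(\iu y_2,\pi+(n+1)\xi,\pi,\dots,\pi),
\end{align}
where $y_1=\ka_0-ns$ and $y_2=(n+1)s-\ka_0$ satisfy
\begin{align}\label{Rates}
(n+1)y_1+ny_2=\ka_0,\qquad|y_i-y|\leq y/(4m).
\end{align}

\begin{lemma}\label{Lem:Vacuum}
If $\si_*$ is large, then $s$ and $\xi$ can be chosen with the following properties.
\begin{enumerate}
\item $\si=E_1+n\Omega$, and $\cos n\xi=\frac34+o(1)$, $E_1=2d-\frac12+o(1)$, $E_2=\frac92-2d+o(1)$.
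\item $\ka(E_1+l\Omega)\geq\ka(E_2-l\Omega)>(2l+\frac32)y$ for $1\leq l\leq n-1$.
\item The denominators in \eqref{Rec} do not vanish, and $M\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Vectors},
\begin{align*}
E_1=2\cosh y_1+2\cos n\xi+2(d-2),\qquad E_2=2\cosh y_2-2\cos(n+1)\xi-2(d-2).
\end{align*}
Hence $(E_1+n\Omega)/n=4d-8+4\cos n\xi+o(1)$, while $\si/n=4d-5+o(1)$. For \emph{each} admissible $s$, the intermediate value theorem provides a $\xi$ with property 1.

For such a pair we have $E_1>-E_2>0$, and $l\mapsto\ka(E_2-l\Omega)$ is concave on $[1,n-1]$. So it suffices to check property 2 at the end points. For $l=1$ we use $|E_2-\Omega|\geq2d+2$ and $y=o(1)$. For $l=n-1$ we have $|E_2-l\Omega|=\si-2E_1$, and
\begin{align*}
\ka(\si-2E_1)=\ka_0-O(\si^{-1})>\ka_0-\tfrac32y=(2l+\tfrac32)y.
\end{align*}
The vectors $\bk_1+lq$ and $\bk_2-lq$ are real except for their first entries, whose imaginary parts have modulus at most $(2l+\frac54)y$. Property 2 thus shows that $D(l)$ and $D(-1-l)$ do not vanish.

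It remains to prove that $M\neq0$ for all but finitely many $s$. We keep $K$ and $q_3=\dots=q_d=\pi$ fixed and let $z_i=e^{\iu q_i}$, $i=1,2$, range over $\C\setminus\{0\}$. The quantities $e(l)=E(K-(n-l)q)$ are Laurent polynomials in $(z_1,z_2)$, with $e(0)=E_1$ and $e(-1)=E_2$. The resonance condition
\begin{align*}
(n+1)e(0)-ne(-1)=\si
\end{align*}
defines an algebraic curve $\Gamma$ in $(\C\setminus\{0\})^2$. Different values of $s$ give different points of $\Gamma$, and $M$ is a quotient of Laurent polynomials. It therefore suffices to find, on each irreducible component of $\Gamma$, one point at which $M$ is defined and nonzero.

Each component is non-compact, so it contains a sequence that leaves every compact set. The equation of $\Gamma$ has the form $h_1(z_1)+h_2(z_2)=\mathrm{const}$, where each $h_i$ has poles at $0$ and $\infty$ and nowhere else. Along a subsequence we thus have $R_i=z_i^{\pm1}\to\infty$ for both $i$, with suitable signs, and
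\begin{align*}
e(l)=CR_1^{n-l}+R_2^{n-l}+O(1)\quad\text{for }-n\leq l\leq n,\qquad C=e^{\pm\ka_0}.
\end{align*}
From now on $o(1)$ refers to this sequence. By the equation of $\Gamma$ we may assume $R_2/R_1\to\rho$ with $\rho^{n+1}=-C$. In particular $|\rho|\neq1$, and for $l\geq1$ we get
\begin{align*}
E_1&=CR_1^n\big(1-\rho^{-1}+o(1)\big),\qquad e(l)=O(|R_1|^{n-1}),\\
e(-1-l)&=CR_1^{n+1+l}\big(1-\rho^l+o(1)\big).
\end{align*}
Since $\Omega=(\si-E_1)/n$ on $\Gamma$, we conclude that
\begin{align*}
D(l)/E_1\to1-l/n,\qquad|D(-1-l)/E_1|\to\infty\qquad(1\leq l\leq n-1).
\end{align*}
By induction in \eqref{Rec}, $E_1^l\tilde c_l\to0$ for $l\geq1$ and $E_1^lc_l\to\hat c_l$, where $\hat c_0=1$ and
\begin{align*}
(1-l/n)\,\hat c_l=\sum_{l_1+l_2=l-1}\hat c_{l_1}\hat c_{l_2}.
\end{align*}
All $\hat c_l$ are positive, so $E_1^{n-1}M\to\sum_{l_1+l_2=n-1}\hat c_{l_1}\hat c_{l_2}>0$.
\end{proof}

We now fix $s$ and $\xi$ as in Lemma \ref{Lem:Vacuum}, and with them $y_1,y_2,E_1,E_2,\Omega$. The critical values of $E$ on $\R^d$ lie in $2d+4\Z$, so $E_1$ and $E_2$ are not critical.

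\subsection{Plane waves}

Write $A=e^{\iu\si t}(u+v)$ and $w=\bar v$, and treat $v$ and $w$ as independent unknowns. We look for power series
\begin{align*}
u+v=\sum_a\zeta^av^a,\qquad u+w=\sum_a\zeta^aw^a
\end{align*}
in $\zeta\in\C^2$, with multi-indices $a=(a_1,a_2)$ and $v^0=w^0=u$. For $a\neq0$, equation \eqref{DNLS} and its conjugate give
\begin{align}\label{Hier}
\begin{aligned}
\iu\dot v^a&=(\si-\Delta)v^a-h^a_+,&\qquad h^a_+&=2u^2v^a+u^2w^a+N^a_+,&\qquad N^a_+&=\sum v^bv^{b'}w^{b''},\\
-\iu\dot w^a&=(\si-\Delta)w^a-h^a_-,&h^a_-&=2u^2w^a+u^2v^a+N^a_-,&N^a_-&=\sum w^bw^{b'}v^{b''}.
\end{aligned}
\end{align}
The sums run over $b+b'+b''=a$ with $b,b',b''\neq a$. By \eqref{Kernel}, every solution that is bounded in $j$ satisfies
\begin{align}\label{Ident}
\begin{split}
\iu\tfrac{\mathrm d}{\mathrm dt}\skp u{v^a+w^a}&=-\skp u{N^a_+-N^a_-},\\
\iu\tfrac{\mathrm d}{\mathrm dt}\skp{u'}{v^a-w^a}&=-\skp u{v^a+w^a}-\skp{u'}{N^a_++N^a_-}.
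\end{split}
\end{align}
We only need the indices $a\leq a_*=(n+1,n)$. Here the order is componentwise, $a<a_*$ means $a\leq a_*$ and $a\neq a_*$, and $|a|=a_1+a_2$.

We feed in the waves $e^{\iu(\bk_1\cdot j+(E_1-\si)t)}$ into $v^{(1,0)}$ and $e^{-\iu(\bk_2\cdot j+(E_2-\si)t)}$ into $w^{(0,1)}$. Then $v^a$ and $w^a$ are proportional to $e^{\iu\nu^at}$ with
\begin{align*}
\nu^a=a_1(E_1-\si)-a_2(E_2-\si)=\big((n+1)a_2-na_1\big)\Omega .
\end{align*}
Notice that $\nu^{a_*}=0$, while $\nu^a\neq0$ for $0<a<a_*$. With $\nu=\nu^a$, we solve \eqref{Hier} in the form
\begin{align}\label{Stat}
v^a=v^a_{\rm in}+G_{\si+\nu}h^a_+,\qquad w^a=w^a_{\rm in}+G_{\si-\nu}h^a_-,
\end{align}
where $v^{(1,0)}_{\rm in}=e^{\iu\bk_1\cdot j}$, $w^{(0,1)}_{\rm in}=e^{-\iu\bk_2\cdot j}$, and all other incoming terms vanish.

\medskip\noindent\emph{Frequencies.}
We call $v^a$ with $a_1-a_2=1$ and $w^a$ with $a_1-a_2=-1$ the \emph{bulk} components, since they would also be present in the empty lattice. All others, including $v^0=w^0=u$, are \emph{core} components. A product of three bulk components can only occur in the source of a bulk component.

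The frequencies $\la$ of $v^a$ and $w^a$ in \eqref{Stat} are
\begin{align*}
\si+\nu^a=E_1+\big(a_2+(1-a_1+a_2)n\big)\Omega,\qquad\si-\nu^a=E_1+\big((1+a_1-a_2)n-a_2\big)\Omega.
\end{align*}
For $0\leq l\leq n-1$ this gives the following list.
\begin{align*}
\begin{array}{c|c|c}
\la&\text{bulk, }|a|=2l+1&\text{core, }|a|=m-(2l+1)\\\hline
E_1+l\Omega&v^{(l+1,\,l)}&w^{(n-l,\,n-l)}\\
E_2-l\Omega&w^{(l,\,l+1)}&v^{(n+1-l,\,n-1-l)}
\end{array}
\end{align*}
Every other component with $0<a<a_*$ is a core component, and has either $\la>\si$ or $\la\leq E_2-(n+1)\Omega=2E_2-\si<-\si$. So only the four components with $l=0$ have $|\la|\leq2d$. We call the two core components among them \emph{radiating}.

Put $\gamma^a=a_1y_1+a_2y_2$ and $\ka_1=\ka_0-y/2$. By \eqref{Rates} we have $|\gamma^a-|a|y|\leq y/4$, $\gamma^{a_*}=\ka_0$, and $\gamma^a<\ka_1$ for $a<a_*$. For all components with $|\la|>2d$, Lemma \ref{Lem:Vacuum} implies
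\begin{align}\label{Gap}
\gamma^a<\ka(\la)\quad\text{(bulk)},\qquad\qquad\ka_1-\gamma^a<\ka(\la)\quad\text{(core)}.
\end{align}

\noindent\emph{Weights.}
For a small $\beta>0$ we set $|j|_\beta=|j_1|+\beta(|j_2|+\dots+|j_d|)$ and, for $c\geq0$,
\begin{align*}
X_c=\{f:e^{-c|j|_\beta}f\in\ell^\infty\},\qquad Y_c=\{f:e^{c|j|_\beta}f\in\ell^1\}.
\end{align*}
Then $X_bX_c\subset X_{b+c}$. The product $X_bY_c$ lies in $Y_{c-b}$ if $b\leq c$, and in $X_{b-c}$ if $b\geq c$.

For $|\la|>2d$ and $x\in\R^d$ with $E(\iu x)<|\la|$, the Neumann series gives
\begin{align*}
\sum_j|G_\la(j)|e^{x\cdot j}=\big(|\la|-E(\iu x)\big)^{-1}.
\end{align*}
Consequently, if $c<\ka(\la)$ and $\beta$ is small, then $G_\la$ is bounded on $X_{c'}$ and $Y_{c'}$ for all $c'\leq c$, and is locally analytic in $\la$. We fix $\beta$ such that this applies to the finitely many pairs in \eqref{Gap} and to $\ka_1<\ka(\si)$. Since $u=G_\si u^3$, the inclusion $u\in Y_c$ implies $u\in Y_{\min\{3c,\ka_1\}}$. Starting from $c=4$ we obtain
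\begin{align*}
u\in Y_{\ka_1},\qquad u^3\in Y_{\ka_0}.
\end{align*}

Near $\la=E_i$, the operator $G_\la$ maps $\ell^1$ to $\ell^\infty$, and it is smooth in $\la$ as a map $Y_b\to X_c$ for $b,c>0$. This follows from \eqref{Green}. Indeed, if $\chi$ is a smooth cut-off near the non-critical value $E_i$, then integration by parts shows that the kernel of $\chi(\Delta)e^{-\iu s\Delta}$ is $O(\jb s^{-N}\jb{|j|}^N)$ for every $N$.

\begin{lemma}\label{Lem:Solve}
Let $0<\mu\leq1$ and $0<a<a_*$. Suppose that the incoming term lies in $X_{\mu\gamma^a}$. Suppose also that the source $N^a_\pm$ of a bulk component lies in $X_{\mu\gamma^a}$ and vanishes for $|a|=1$, and that the source of a core component lies in $Y_{\ka_1-\gamma^a}$. Then, for $\nu$ near $\nu^a$, system \eqref{Stat} has a unique solution in $X_{\mu\gamma^a}\times X_{\mu\gamma^a}$. Its non-radiating core components lie in $Y_{\ka_1-\gamma^a}$, and the solution operator between these spaces is bounded and smooth in $\nu$.
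\end{lemma}

\begin{proof}
Multiplication by $u^2$ maps $X_{\mu\gamma^a}$ into $Y_{\ka_1}$, and is compact as a map into $\ell^1$. By \eqref{Gap} and the Fredholm alternative, all claims follow once we know that the homogeneous system has only the zero solution.

Let $(v,w)$ be a solution of the homogeneous system. It is bounded by Lemma \ref{Lem:Linear}, and we set $B=\norm v_\infty+\norm w_\infty$. Applying \eqref{Ident} to $e^{\iu\nu t}(v,w)$ and using $\nu\neq0$ we find
\begin{align*}
\skp u{v+w}=\skp{u'}{v-w}=0.
\end{align*}
Lemma \ref{Lem:Waves} now gives $|v_0|+|w_0|\lesssim B/\si$. It also shows that $h=2u^2v+u^2w$ has the form $h=h_0\delta_0+\check h$ with $\norm{\check h}_1\lesssim B/\si$. From
\begin{align*}
v=h_0G_{\si+\nu}\delta_0+G_{\si+\nu}\check h
\end{align*}
and assertion 4 of Lemma \ref{Lem:Linear} we first get $|h_0G_{\si+\nu}(0)|\lesssim B/\si$, and then $\norm v_\infty\lesssim B/\si$. The same holds for $w$. All constants here depend only on $d$, so $B=0$ if $\si_*$ is large.
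\end{proof}

Lemma \ref{Lem:Solve} can be applied inductively. Indeed, all components with index $b$ lie in $X_{\mu\gamma^b}$, so all sources lie in $X_{\mu\gamma^a}$. Each term in a core source with $a<a_*$ contains a core factor of some index $b$. This factor is non-radiating because $|b|\leq m-2$, so the term lies in $Y_{\ka_1-\gamma^b}X_{\gamma^a-\gamma^b}\subset Y_{\ka_1-\gamma^a}$.

For real wave vectors with $E(\bk_i)=E_i$ we can use any $\mu$, and by uniqueness the result does not depend on this choice. We define the \emph{amplitude} of the process \eqref{Res} by
\begin{align*}
\calM(\bk_1,\bk_2)=\skp u{N^{a_*}_+-N^{a_*}_-}.
\end{align*}

\begin{lemma}\label{Lem:Amplitude}
There exist $\bk_1,\bk_2\in\R^d$ with $E(\bk_i)=E_i$ and $\calM(\bk_1,\bk_2)\neq0$.
\end{lemma}

\begin{proof}
We deform \eqref{Vectors} into
\begin{align*}
\bk_1(\tau)=(-\iu\tau y_1,\xi_1(\tau),0,\dots,0),\qquad\bk_2(\tau)=(\iu\tau y_2,\pi+\xi_2(\tau),\pi,\dots,\pi),
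\end{align*}
where $\xi_1(1)=n\xi$, $\xi_2(1)=(n+1)\xi$, and $E(\bk_i(\tau))=E_i$. Explicitly,
\begin{align*}
\cos\xi_1(\tau)&=\cos n\xi+\cosh y_1-\cosh\tau y_1,\\
\cos\xi_2(\tau)&=\cos(n+1)\xi-\cosh y_2+\cosh\tau y_2.
\end{align*}
Both right hand sides equal $\frac34+o(1)$ for $|\tau|<2$. So the $\xi_i$ are holomorphic there, and real on both coordinate axes. In particular, the wave vectors are real for imaginary $\tau$. On a thin rectangle $\calR=\{|\Re\tau|<1,\ |\Im\tau|<\tau_0\}$ we have $|\Im\xi_i|\leq\beta y_i/2$, so the incoming waves are bounded holomorphic functions of $\tau$ with values in $X_{y_i}$.

We apply Lemma \ref{Lem:Solve} with $\mu=1$. All components are then bounded and holomorphic on $\calR$ in their respective spaces. We claim that
\begin{align*}
v^{(l+1,l)}\in c_l\,e^{\iu(\bk_1+lq)\cdot j}+X_{\gamma^a-y/2},\qquad w^{(l,l+1)}\in\tilde c_l\,e^{-\iu(\bk_2-lq)\cdot j}+X_{\gamma^a-y/2}
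\end{align*}
for $0\leq l\leq n-1$. Here $a$ is the respective index, $c_l$ and $\tilde c_l$ are given by \eqref{Rec} at $\bk_i(\tau)$, and the remainders are again bounded and holomorphic.

For $l=0$ the claim holds because $h^a_\pm\in\ell^1$. For $l\geq1$, the terms in $h^a_\pm$ with a core factor belong to $X_0$. A product of three bulk components is a plane wave plus an element of $X_{\gamma^a-y/2}$. By \eqref{Gap}, the Green operator preserves this space and divides the plane wave by $D(l)$ or $D(-1-l)$, respectively. This proves the claim.

Now consider $a=a_*$. The products of three bulk components occur only in $N^{a_*}_+$, and their sum is
\begin{align*}
M(\tau)\,e^{\iu K(\tau)\cdot j}+X_{\ka_1},\qquad K(\tau)=(n+1)\bk_1(\tau)-n\bk_2(\tau).
\end{align*}
Every other term of $N^{a_*}_\pm$ contains a non-radiating core factor, since a radiating factor must be accompanied by $u$. Such a term lies in $Y_{\ka_1-\gamma^b}X_{\ka_0-\gamma^b}\subset X_{\ka_1}$. Since $u\in Y_{\ka_1}$, and by \eqref{SW}, we obtain for imaginary $\tau\in\calR$
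\begin{align}\label{Pole}
\calM\big(\bk_1(\tau),\bk_2(\tau)\big)=M(\tau)\,\frac{\skp{u^3}{e^{\iu K(\tau)\cdot j}}}{\si-E(K(\tau))}+H(\tau),
\end{align}
where $H$ is bounded and holomorphic on $\calR$.

The right hand side of \eqref{Pole} is meromorphic on $\calR$. As $\tau\uparrow1$ along the real axis, $K(\tau)$ tends to $(-\iu\ka_0,0,\dots,0)$ modulo $2\pi$. The denominator is positive and tends to $0$, and the numerator tends to $\sum_ju_j^3e^{\ka_0j_1}>0$. Moreover $M(\tau)\to M\neq0$ by Lemma \ref{Lem:Vacuum}. So the right hand side is unbounded, and it cannot vanish on the whole imaginary segment.
\end{proof}

\subsection{Wave packets}

We now replace the plane waves by localized ones. We denote by $\calS(\R;X)$ the space of Schwartz functions with values in a Banach space $X$. Recall that $u$ and $u'$ belong to $Y_4$, so \eqref{Ident} makes sense for data in $X_1$.

\begin{lemma}\label{Lem:Packets}
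System \eqref{Hier} has a solution $V^a=(v^a,w^a)$, $0<a<a_*$, with components in $C(\R;\ell^1)\cap\calS(\R;X_1)$, such that $N^{a_*}_\pm\in\calS(\R;X_1)$ and
\begin{align*}
\int_\R\skp u{N^{a_*}_+-N^{a_*}_-}\dd t\neq0.
\end{align*}
\end{lemma}

\begin{proof}
Take $\bk_1,\bk_2$ from Lemma \ref{Lem:Amplitude} and put $\mu=1/\ka_0$, so that $\mu\gamma^a\leq1$. Let $\chi\geq0$ be a Schwartz function on $\R^d$ with $\chi(0)>0$ and compactly supported Fourier transform. For large $L$ we set
\begin{align*}
v^{(1,0)}_{\rm in}(t)=e^{\iu t(\Delta-\si)}\big(e^{\iu\bk_1\cdot j}\chi(j/L)\big),\qquad w^{(0,1)}_{\rm in}(t)=e^{-\iu t(\Delta-\si)}\big(e^{-\iu\bk_2\cdot j}\chi(j/L)\big).
\end{align*}
We call an $L$-dependent function a \emph{packet} in $X$, with carrier $\nu$ and limit $P$, if it equals $e^{\iu\nu t}P_L(t/L)$, where the $P_L$ have Fourier support in a fixed compact set and $P_L\to P$ in $\calS(\R;X)$. Products of packets are packets. A temporal Fourier multiplier with a smooth operator-valued symbol maps packets to packets, and it acts on the limit by the value of the symbol at the carrier.

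For $v^{(1,0)}_{\rm in}$ we have
\begin{align*}
P_L(s)_j=\int e^{\iu(\bk_1+k/L)\cdot j}\,e^{\iu sL(E(\bk_1+k/L)-E_1)}\,\hat\chi(k)\dd k .
\end{align*}
Since $\nabla E(\bk_1)\neq0$, integration by parts bounds $P_L$ and its $s$-derivatives by $C_N\jb s^{-N}\jb{|j|}^N$, uniformly in $L$. So $v^{(1,0)}_{\rm in}$ is a packet in $X_{\mu y_1}$ with carrier $\nu^{(1,0)}$ and limit $\chi_1(s)e^{\iu\bk_1\cdot j}$, where $\chi_i(s)=\chi(s\nabla E(\bk_i))$. The analogous statement holds for $w^{(0,1)}_{\rm in}$.

We define $V^a$ inductively by applying the solution operator of Lemma \ref{Lem:Solve} as a Fourier multiplier in time. Then $V^a$ solves \eqref{Hier}. It is a packet in the spaces of that lemma, with carrier $\nu^a$, and its limit is $\chi_1^{a_1}\chi_2^{a_2}$ times the plane wave solution. Because $\nu^{a_*}=0$, we get
\begin{align*}
\frac1L\int_\R\skp u{N^{a_*}_+-N^{a_*}_-}\dd t\ \longrightarrow\ \calM(\bk_1,\bk_2)\int_\R\chi_1^{n+1}\chi_2^n\dd s\neq0,
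\end{align*}
and we fix a large $L$.

It remains to show that all components belong to the algebra $\calP$ of continuous $\ell^1$-valued functions with polynomial growth in $t$. The incoming terms do, since $\norm{e^{\iu t\Delta}}_{\ell^1\to\ell^1}\lesssim\jb t^{d/2}$. For core components, and for $|a|=1$, the function $h^a_\pm$ lies in $\calS(\R;\ell^1)$. By \eqref{Green}, the corresponding term in \eqref{Stat} is
\begin{align*}
-\iu\int_0^\infty e^{\iu s(\si-\Delta)}h^a_\pm(t\pm s)\dd s\in\calP.
\end{align*}
For the remaining bulk components we have $h^a_\pm\in\calP$ by induction. On the temporal spectrum of $h^a_\pm$, the symbol $G_{\si\pm\nu}$ is smooth with values in the bounded operators on $\ell^1$. So it acts by convolution with a Schwartz kernel, and this preserves $\calP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Inelastic}]
Suppose for contradiction that $\Phi(\si,f)=\Phi(\si,\bar f)$ for all small $f\in\ell^1$. The map
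\begin{align*}
(\theta_0,\om,f)\mapsto e^{\iu\theta_0}(u_\om+\Pi_\om f)-u
\end{align*}
is a real-analytic chart of $\ell^1(\Z^d)$ near $(0,\si,0)$. If the initial datum $v(0)$ satisfies $\om=\Phi(\si,f)$, then Lemma \ref{Lem:Manifold} applies in both time directions. So the corresponding solution $V=(v,\bar v)$ is a real-analytic function of $(\theta_0,f)$ with values in $L^\infty(\R;\ell^2\times\ell^2)$. We extend the chart, the function $\Phi(\si,\cdot)$, and this family holomorphically to the complexified spaces. The extended family solves the equations for $(v,w)$, and the extended chart parametrizes all small pairs $(v,w)\in\ell^1\times\ell^1$.

Take $V^a$ from Lemma \ref{Lem:Packets}, and let $(\theta_0,\om,f)(\zeta)$ be the coordinates of
\begin{align*}
P(\zeta)=\sum_{0<a<a_*}\zeta^aV^a(0)
\end{align*}
for small $\zeta\in\C^2$. Let $\hat V(t;\zeta)$ be the member of our family with parameters $(\theta_0(\zeta),f(\zeta))$. Its Taylor coefficients $\hat V^a$ solve \eqref{Hier}, and by Cauchy's estimates they are \emph{bounded} in $\ell^2$, uniformly in $t\in\R$. The initial data $\hat V(0;\zeta)$ and $P(\zeta)$ differ only in the coordinate $\om$. Hence
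\begin{align*}
\hat V(0;\zeta)-P(\zeta)=\phi(\zeta)H(\zeta),\qquad\phi(\zeta)=\Phi(\si,f(\zeta))-\om(\zeta)=\sum_{a\neq0}\phi^a\zeta^a,
\end{align*}
where $H$ is holomorphic and $H(0)=(u',u')$.

We show by induction that $\phi^a=0$ and $\hat V^a=V^a$ for $0<a<a_*$. If this holds for all $0<b<a$, then $\hat V^a-V^a$ solves the homogeneous version of \eqref{Hier} in $\ell^2$, with initial datum $\phi^a(u',u')$. Thus
\begin{align*}
\hat V^a-V^a=\phi^a\,(u'+\iu tu,\ u'-\iu tu).
\end{align*}
The left hand side is bounded in $t$ at the site $j=0$, so $\phi^a=0$.

It follows that $\hat V^{a_*}=(\hat v,\hat w)$ solves \eqref{Hier} with the sources $N^{a_*}_\pm$ from Lemma \ref{Lem:Packets}. By the first identity in \eqref{Ident}, $\skp u{\hat v+\hat w}$ has two different limits as $t\to\pm\infty$. One of them is nonzero, so the second identity shows that $\skp{u'}{\hat v-\hat w}$ is unbounded. This is the desired contradiction.
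\end{proof}

\section{Existence of growing solutions}\label{sec:Growth}

\subsection{Finite chains of transitions}

We first show that a transition is robust against radiation which is already dispersed, however large its power may be. In the next two lemmas $(\theta^*,\om^*,r^*)$ is a transition between $\si_-,\si_+\in\calK$ of size at most $\eta$, where $\eta$ is small.

\begin{lemma}\label{Lem:Compare}
For each $\eps'>0$ there exists $\eps\in(0,\eta)$ such that the following holds for all $\tau>0$. If a solution to \eqref{Mod} on $[-\tau,\infty)$ satisfies $r(-\tau)\in\ell^2$ and
\begin{align*}
e^{\iu\theta(0)}=1,\qquad|\om(-\tau)-\om^*(-\tau)|+\norm{U\big(r(-\tau)-r^*(-\tau)\big)}_S\leq\eps,
\end{align*}
then $|\om(\infty)-\si_+|\leq\eps'$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lem:Stability}, both solutions have $S$-norm $O(\eta)$. Let $F_i^*$ be the values of $F_i$ along the transition, put $\psi=|e^{\iu\theta}-e^{\iu\theta^*}|$, and define for $t\geq-\tau$
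\begin{align*}
R(t)&=\norm{r^*}_{L^2(-\tau,t;\ell^2_-)},&\Theta(t)&=\norm{\psi r^*}_{L^2(-\tau,t;\ell^2_-)},\\
Z(t)&=\norm{r-r^*}_{S(-\tau,t)},&I(t)&=\eps+\int_{-\tau}^t|F_1-F_1^*|+|F_2-F_2^*|\dd s.
\end{align*}
Then $|\om-\om^*|\leq I\lesssim1$ and $\Theta\leq2R\lesssim\eta$.

The difference of the terms $e^{\iu\theta}F_3$ is bounded in $\ell^2_+$ by
\begin{align*}
\big(C(d)/\si_*+C\eta\big)\norm{r-r^*}_-+C(\psi+I)\norm{r^*}_-.
\end{align*}
The difference of the cubic terms is $O(\eta^2Z)$ in $L^1\ell^2$. For $i=1,2$ we have
\begin{align*}
|F_i-F_i^*|\lesssim\big(\norm{r^*}_-+\norm{r-r^*}_-\big)\big(\norm{r-r^*}_-+(\psi+I)\norm{r^*}_-\big).
\end{align*}
Lemma \ref{Lem:Linear} therefore gives
\begin{align*}
Z\lesssim\eps+\Theta+IR,\qquad I\lesssim\eps+(R+Z)(Z+\Theta+IR).
\end{align*}
The first bound implies $R+Z\lesssim R+\eps$. So $I\lesssim\eps+R\Theta+R^2I$, and hence
\begin{align}\label{Ibound}
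I(t)\lesssim\eps+R(t)\Theta(t).
\end{align}
Since the phases agree at $t=0$, we also have
\begin{align}\label{Phase}
\psi(t)\leq\Big|\int_0^tI(s)\dd s\Big|+I(\max\{t,0\}).
\end{align}

For $t\leq0$ the $W$-bound gives $R(t)\lesssim\eta\jb t^{-4/5}$. Let $B=\sup_{-\tau\leq t\leq0}\jb t^{2/5}\Theta(t)$. As $\jb t^{-6/5}$ is integrable, \eqref{Ibound} and \eqref{Phase} yield $\psi(t)\lesssim\eps\jb t+\eta B$. Because $\psi\leq2$, this implies $\psi(t)\lesssim(\eps\jb t)^{2/5}+\eta B$. Using the $W$-bound again we find
\begin{align*}
\Theta(t)\lesssim\eta\,\eps^{2/5}\jb t^{-2/5}+\eta^2B\jb t^{-4/5}.
\end{align*}
Thus $\Theta(0)\leq B\lesssim\eps^{2/5}$, uniformly in $\tau$.

For $t\geq0$ we have $\psi(t)\lesssim\jb t(\eps+\Theta(t))$. Gronwall's lemma for $\Theta^2$ gives $\Theta(T)\leq C(T)\eps^{2/5}$ for each $T$, and so
\begin{align*}
\Theta(\infty)\leq C(T)\eps^{2/5}+2\norm{r^*}_{L^2(T,\infty;\ell^2_-)}.
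\end{align*}
We choose first $T$ large and then $\eps$ small, and conclude by \eqref{Ibound}.
\end{proof}

We say that a solution $A\in C(\R;\ell^2)$ \emph{settles at} $\si$ if it has coordinates $(\theta,\om,r)$ for all large $t$, if $\om(t)\to\si$, and if $U(-t)r(t)$ converges in $\ell^2$ as $t\to\infty$.

\begin{lemma}\label{Lem:Glue}
Let $p>2$ and $\eps'>0$, and suppose that $A$ settles at $\si_-$. For every sufficiently large $T$ there is a solution $\tilde A$ that settles within distance $\eps'$ of $\si_+$ and satisfies
\begin{align*}
\sup_{0\leq t\leq T}\norm{\tilde A(t)-A(t)}_p\leq\eps',\qquad\sup_{t\geq T}\ \dist_{\ell^p}\big(\tilde A(t),\calO_{\si_-}\big)\leq C\eta,
\end{align*}
where $C$ depends only on $d$ and $\calK$. If $A$ is an exact standing wave, we can take $T=0$.
\end{lemma}

\begin{proof}
Take $\eps$ from Lemma \ref{Lem:Compare}. By Lemma \ref{Lem:Linear}, for all large $T$ we have
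\begin{align*}
|\om(T)-\si_-|+\norm{Ur(T)}_S+\sup_{t\geq0}\norm{U(t)r(T)}_p\leq\eps/2.
\end{align*}
For $\tau>0$ and $z$ in the closed unit disc of $\C$, let $A^z$ be the solution whose coordinates at time $T$ are
\begin{align*}
\big(\theta(T),\ \om(T),\ r(T)+z\,r^*(-\tau)\big).
\end{align*}
Since $\norm{r^*(-\tau)}_2\lesssim\eta$, Lemma \ref{Lem:Stability} applies for $t\geq T$, on a slightly larger interval than $\calK$. It shows that $A^z$ settles, and that its coordinates satisfy $\norm{r^z(t)}_p+|\om^z(t)-\si_-|\lesssim\eta$ for $t\geq T$. This is the second estimate.

By Lemma \ref{Lem:Stability} in the backward direction and Lemma \ref{Lem:Linear}, we have $\norm{r^*(-\tau)}_p\to0$ and $\om^*(-\tau)\to\si_-$ as $\tau\to\infty$. By the continuity of the flow in $\ell^p$, we can fix $\tau$ such that the first estimate holds for all $z$ and such that $|\om^*(-\tau)-\si_-|\leq\eps/2$.

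It remains to make the phonons arrive with the right phase. The map $z\mapsto e^{\iu\theta^z(T+\tau)}$ is continuous on the disc, so by Brouwer's theorem it has a fixed point $z$, and necessarily $|z|=1$. The solution $t\mapsto\bar zA^z(T+\tau+t)$ has phase $0$ at $t=0$. At $t=-\tau$ it has frequency $\om(T)$ and radiation $r^*(-\tau)+\bar z\,r(T)$. Lemma \ref{Lem:Compare} applies, and we take $\tilde A=A^z$.
\end{proof}

\subsection{Infinite chains}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
For each integer $i\geq0$ we choose a compact interval $\calK\subset(\si_*,\infty)$ that contains $\si([i,i+1])$ in its interior, and a small $\eta$ with $C\eta\leq\delta/4$ in Lemma \ref{Lem:Glue}. We take $\Lambda$ from Corollary \ref{Cor:Transitions} and decrease it such that $\calK$ contains the $\Lambda$-neighbourhood of $\si([i,i+1])$, and such that frequencies in $\calK$ at distance at most $\Lambda$ have profiles at $\ell^p$-distance at most $\delta/4$. Then we divide $[i,i+1]$ into finitely many intervals on which $\si$ varies by at most $\Lambda/2$. This gives points $0=s_0<s_1<\dots\to\infty$, and we denote by $\Lambda_n$ the number attached to $[s_n,s_{n+1}]$.

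Let $A^0(t)=e^{\iu\si(0)t}u_{\si(0)}$. Suppose that $A^n$ settles at a frequency $\si_n$ with $|\si_n-\si(s_n)|\leq\Lambda_n/2$. By Corollary \ref{Cor:Transitions} there is a transition from $\si_n$ to $\si(s_{n+1})$. We apply Lemma \ref{Lem:Glue} with
\begin{align*}
\eps'=\min\{2^{-n-2}\delta,\ \Lambda_{n+1}/2\}
\end{align*}
and with $T=T_n$, where $T_0=0$ and $T_n\geq T_{n-1}+1$. This defines $A^{n+1}$ and completes the induction step.

The solutions $A^n$ converge in $\ell^p$, locally uniformly on $[0,\infty)$, to a solution $A$ with $\norm{A(0)-u_{\si(0)}}_p\leq\delta/2$. For $t\in[T_n,T_{n+1}]$ and $s\in[s_n,s_{n+1}]$, each of the three quantities
\begin{align*}
\norm{A(t)-A^{n+1}(t)}_p,\qquad\dist_{\ell^p}\big(A^{n+1}(t),\calO_{\si_n}\big),\qquad\norm{u_{\si_n}-u_{\si(s)}}_p
\end{align*}
is at most $\delta/4$. The theorem follows with the piecewise linear function given by $s(T_n)=s_n$.
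\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Main}]
We apply Theorem \ref{Thm:Main} with $p=3$, $\delta=1$ and $\si(s)=2\si_*+s$, and set $R_*=\norm{u_{2\si_*}}_\infty+1$. The first claim follows from Lemma \ref{Lem:Waves}.

Let $A$ be this solution. Given a level $H$, choose $T$ with $|A_0(T)|>H+1$. If $\tilde A$ is another solution with $\norm{\tilde A(0)}_\infty\leq R$, then Gronwall's lemma gives
\begin{align*}
\sup_je^{-|j|}|\tilde A_j(T)-A_j(T)|\leq C(R,T)\,\sup_je^{-|j|}|\tilde A_j(0)-A_j(0)|.
\end{align*}
Hence $|\tilde A_0(T)|>H$ whenever $\tilde A(0)$ is sufficiently close to $A(0)$ on a sufficiently large finite box. Continuing $A(0)$ periodically from this box proves the third claim. For random data as in the second claim, closeness on the box is an event of positive probability. Infinitely many translates of this event are independent, so one of them occurs almost surely. Thus $\norm{\tilde A(T)}_\infty>H$ almost surely, and we let $H\to\infty$ along the integers.
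\end{proof}

\begin{thebibliography}{RCKG00}

\bibitem[Arn64]{Arn64} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964), 581--585.

\bibitem[Bam13]{Bam13} D.~Bambusi, \emph{Asymptotic stability of breathers in some Hamiltonian networks of weakly coupled oscillators}, Comm. Math. Phys. \textbf{324} (2013), 515--547.

\bibitem[CK01]{CK01} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem[DLS00]{DLS00} A.~Delshams, R.~de la Llave, and T.~M. Seara, \emph{A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\mathbb T^2$}, Comm. Math. Phys. \textbf{209} (2000), 353--392.

\bibitem[DP93]{DP93} T.~Dauxois and M.~Peyrard, \emph{Energy localization in nonlinear lattices}, Phys. Rev. Lett. \textbf{70} (1993), 3935--3938.

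\bibitem[DSS20]{DSS20} B.~Dodson, A.~Soffer, and T.~Spencer, \emph{The nonlinear Schr\"odinger equation on $\Z$ and $\R$ with bounded initial data: examples and conjectures}, J. Stat. Phys. \textbf{180} (2020), 910--934.

\bibitem[EJ03]{EJ03} J.~C. Eilbeck and M.~Johansson, \emph{The discrete nonlinear Schr\"odinger equation -- 20 years on}, in: Localization and Energy Transfer in Nonlinear Systems, World Scientific, 2003; arXiv:nlin/0211049.

\bibitem[GG22]{GG22} F.~Giuliani and M.~Guardia, \emph{Arnold diffusion in Hamiltonian systems on infinite lattices}, arXiv:2204.10602.

\bibitem[Her11]{Her11} M.~Herrmann, \emph{Homoclinic standing waves in focusing DNLS equations}, Discrete Contin. Dyn. Syst. \textbf{31} (2011), 737--752.

\bibitem[HPTV15]{HPTV15} Z.~Hani, B.~Pausader, N.~Tzvetkov, and N.~Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi \textbf{3} (2015), e4.

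\bibitem[JA00]{JA00} M.~Johansson and S.~Aubry, \emph{Growth and decay of discrete nonlinear Schr\"odinger breathers interacting with internal modes or standing-wave phonons}, Phys. Rev. E \textbf{61} (2000), 5864--5879.

\bibitem[Joh01]{Joh01} M.~Johansson, \emph{Decay of DNLS breathers through inelastic multiphonon scattering}, arXiv:nlin/0012064.

\bibitem[KLS14]{KLS14} V.~Kaloshin, M.~Levi, and M.~Saprykina, \emph{Arnold diffusion in a pendulum lattice}, Comm. Pure Appl. Math. \textbf{67} (2014), 748--775.

\bibitem[MA94]{MA94} R.~S. MacKay and S.~Aubry, \emph{Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators}, Nonlinearity \textbf{7} (1994), 1623--1643.

\bibitem[MP10]{MP10} A.~Mielke and C.~Patz, \emph{Dispersive stability of infinite-dimensional Hamiltonian systems on lattices}, Appl. Anal. \textbf{89} (2010), 1493--1512.

\bibitem[MY21]{MY21} M.~Maeda and M.~Yoneda, \emph{Asymptotic stability of soliton for discrete nonlinear Schr\"odinger equation on one-dimensional lattice}, arXiv:2112.00998.

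\bibitem[RABT00]{RABT00} K.~\O. Rasmussen, S.~Aubry, A.~R. Bishop, and G.~P. Tsironis, \emph{Discrete nonlinear Schr\"odinger breathers in a phonon bath}, Eur. Phys. J. B \textbf{15} (2000), 169--175.

\bibitem[RCKG00]{RCKG00} K.~\O. Rasmussen, T.~Cretegny, P.~G. Kevrekidis, and N.~Gr{\o}nbech-Jensen, \emph{Statistical mechanics of a discrete nonlinear system}, Phys. Rev. Lett. \textbf{84} (2000), 3740--3743.

\bibitem[SK05]{SK05} A.~Stefanov and P.~G. Kevrekidis, \emph{Asymptotic behaviour of small solutions for the discrete nonlinear Schr\"odinger and Klein--Gordon equations}, Nonlinearity \textbf{18} (2005), 1841--1857.

\bibitem[SW90]{SW90} A.~Soffer and M.~I. Weinstein, \emph{Multichannel nonlinear scattering for nonintegrable equations}, Comm. Math. Phys. \textbf{133} (1990), 119--146.

\bibitem[Vuo23]{Vuo23} A.~Vuoksenmaa, \emph{Dynamics of the infinite discrete nonlinear Schr\"odinger equation}, arXiv:2303.06325.

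\bibitem[Wei99]{Wei99} M.~I. Weinstein, \emph{Excitation thresholds for nonlinear localized modes on lattices}, Nonlinearity \textbf{12} (1999), 673--691.

\bibitem[ZS88]{ZS88} V.~E. Zakharov and E.~I. Schulman, \emph{On additional motion invariants of classical Hamiltonian wave systems}, Physica D \textbf{29} (1988), 283--320.

\end{thebibliography}

\end{document}
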